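\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Rem}[Def]{Remark}
\newtheorem{Exam}[Def]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Leb}{{\rm Leb}}

\title{On Layered Couplings and the Critical Temperature of Ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The critical temperature of every translation invariant Ising ferromagnet
with summable pair couplings on $\Z^d$ is determined up to a universal
factor, and so is the critical point of the corresponding percolation
model. The couplings need not be monotone or regular, and the factor does
not depend on $d$. The formula compares the energy of a domain with an
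entropy which records the arithmetic of the couplings. In particular, a
chain with couplings $J(n)\ge 0$ has a phase transition if and only if
$\sum_n\min(n,L)J(n)$ grows at least logarithmically in $L$. The proof
cuts the coupling into layers, and keeps each layer in reserve until a
random coarse graining reaches its scale.
\end{abstract}

\section{Introduction and preliminaries}

Whether a ferromagnet with pair couplings $J$ orders, and at which
temperature, is one of the oldest questions of statistical mechanics. It
is delicate already for a chain. Ruelle \cite{ruelle} excluded a phase
transition when $\sum nJ(n)<\infty$, and Kac and Thompson \cite{kt}
conjectured that this condition is exact. Dyson \cite{dyson1,dyson2}
proved that there is a transition for $J(n)=n^{-s}$, $1<s<2$, but he also
disproved the conjecture, which left the problem of finding the correct
criterion. The conditions for absence of order were improved by Rogers and
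Thompson \cite{rt} and by Berbee \cite{berbee}. Order for $J(n)=n^{-2}$ is
due to Fr\"ohlich and Spencer \cite{fs} and, for percolation, to Newman
and Schulman \cite{ns}; see \cite{abcw,dgt} for modern treatments. These
existence proofs need a pointwise lower bound on $J$. Recently, Hartarsky,
Severo and Teixeira \cite{hst} showed that a weighted graph percolates if
the boundary of every finite set $B$ weighs at least $C|B|^{\gamma}$, where
$\gamma>0$ and $C$ is large. This allows very irregular couplings, and it
solved the truncation problem in dimension $d\ge 2$.

Here we solve the problem of Kac, Thompson and Dyson in a quantitative
form, and in all dimensions at once. To each coupling $J$ on $\Z^d$ we
attach an explicit ratio $\Gamma(J)\in(0,\infty]$ of entropy to energy
(Definition \ref{main def}), and we prove that the critical point of
percolation satisfies
\begin{equation}\label{main}
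 2^{-8}\,\Gamma(J)\le \beta_c(J)\le 2^{20}\,\Gamma(J).
\end{equation}
The lower bound is Theorem \ref{high}, and the upper bound is Theorem
\ref{low}. The estimate passes to Ising and Potts models, it takes a
simpler form for monotone couplings, and it contains a necessary and
sufficient condition for a chain to order (Theorem \ref{critical}). The
entropy in $\Gamma(J)$ can be much larger than the one in the classical
domain wall heuristic \cite{thouless}. For this reason a logarithmic
isoperimetric inequality, which is all that the borderline chains satisfy,
gives by itself no bound on $\beta_c$ (Example \ref{dyadic}).

Our starting point is the work of Houdr\'e and Kawai \cite{hk} on layered
stable processes. They split a L\'evy measure according to the size of the
jumps, locate the layers by means of the inverse of its tail, and show that
each range of scales is governed by its own layer. We regard $J$ as a
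L\'evy measure and cut it in this way into infinitely many layers. We then
merge sites into larger and larger blocks. Each merger is paid for by
weakening some couplings, and a layer pays almost nothing before its scale
is reached.

Some other debts should be recorded. Contraction along a random edge is
Karger's device \cite{karger}, and always merging a smallest block is a
familiar trick from spanning tree algorithms. To our knowledge, the use of
such algorithms for weighted percolation originates in \cite{hst}. The
proof of Theorem \ref{high} adapts the renormalization of crossings in
\cite{an,dgt}, to which we add the sublattices. The ``only if'' half of
Theorem \ref{critical} (iii) also follows from the renewal method of
\cite{berbee}. Finally, the onset of order in Ising chains is the subject
of a very recent preprint of Wang, Li, Chen and Yao \cite{wlcy}, whose text
we have not been able to consult. It may overlap with the consequences of
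(\ref{main}) for chains, in parts (ii) and (iii) of Theorem
\ref{critical}, and we claim no priority over it for these.

We now fix the notation. We write $\N=\{1,2,\ldots\}$ and
$a\wedge b=\min(a,b)$, while $\Leb$ is Lebesgue measure and $|B|$ is the
cardinality of $B$. The relation $f\asymp g$ means that $cg\le f\le Cg$
for two positive finite constants. For nonzero $x,g\in\Z^d$, we put
$|x|_g=|n|$ if $x=ng$ with $n\in\Z$, and $|x|_g=\infty$ if $x\notin\Z g$.
A vector of $\Z^d$ is primitive if its coordinates have no common factor.

A {\it coupling} is a function $J:\Z^d\to[0,\infty)$ with $J(0)=0$,
$J(x)=J(-x)$ and
\[
 0<|J|:=\frac12\sum_{x\in\Z^d}J(x)<\infty .
\]
In percolation with parameter $\beta>0$, the edges $\{x,y\}$ are open
independently, with probabilities $1-e^{-\beta J(x-y)}$. Let
$\theta(\beta)$ be the probability that the open cluster of $0$ is
infinite, and let $\beta_c(J)=\inf\{\beta:\theta(\beta)>0\}$, with
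$\inf\emptyset=\infty$. Counting self-avoiding paths gives the mean field
bound
\begin{equation}\label{mean field}
 \beta_c(J)\ge \frac{1}{2|J|}.
\end{equation}
For an integer $Q\ge2$, the $Q$-state Potts model has the Hamiltonian
$-\sum_{\{x,y\}}J(x-y){\bf 1}(\sigma_x=\sigma_y)$. The case $Q=2$ is the
Ising model, up to a factor $2$ in the temperature. Let $\beta_c^Q(J)$ be
the infimum of the inverse temperatures at which the spontaneous
magnetization is positive. This magnetization is the percolation
probability of the wired random cluster measure, which lies stochastically
between independent percolation at $\beta/Q$ and at $\beta$. Hence the
following comparison, for which we refer to Aizenman, Chayes, Chayes and
Newman \cite{accn}.

\begin{Lem}\label{comparison}
For every coupling $J$ and every $Q\ge 2$,
$\beta_c(J)\le\beta_c^Q(J)\le Q\beta_c(J)$.
\end{Lem}

Apart from this lemma, the only result used without proof is the van den
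Berg--Kesten inequality \cite{bk}: the probability that several connections
are realized by edge-disjoint open paths is at most the product of their
probabilities.

\section{Definition and basic properties}

The ratio $\Gamma(J)$ only involves the heaviest line through the origin,
together with the total mass off that line.

\begin{Def}\label{main def}
Let $J$ be a coupling. Choose a primitive $\xi\in\Z^d$ which maximizes
$\sum_{n\in\N}J(n\xi)$, and call $\Z\xi$ the axis. Let $\nu$ be the
measure of total mass $|J|$ on $\N\cup\{\infty\}$ such that
$\nu(\{n\})=J(n\xi)$, $n\in\N$. The energy function of $J$ is
\[
 \Phi(L)=\int (n\wedge L)\,\nu(dn),\quad L\ge 1.
\]
For $k\in\N$, the $k$-th multiplicity $M_k$ is the largest $m\in\N$ such
that
\[
 \nu(m\N)>(1-2^{-k})|J|,
\]
and $M_k=0$ if there is no such $m$. If $M_1\ge1$, we set
\begin{equation}\label{def of Gamma}
 \Gamma(J)=\sup_{k\in\N}\frac{M_1+\cdots+M_k}{\Phi(2^kM_1)},
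\end{equation}
while $\Gamma(J)=1/|J|$ if $M_1=0$.
\end{Def}

The sequence $M_k$ is finite, since $\nu(m\N)\to0$, and it is
nonincreasing. We have $M_1\ge1$ exactly when some line carries more than
half of the mass, and the axis is then unique. For $d=1$, $\nu$ is just the
restriction of $J$ to $\N$, and $M_k\ge 1$ for all $k$.

For an integer $L$, $2\Phi(L)$ is the total coupling between $L$
consecutive sites of the axis and the rest of the lattice. If a fraction
$2^{-k}$ of the coupling is ignored, the axis falls into $M_k$ sublattices
which do not interact. Each of them can choose the $k$-th binary digit of
the position of its own domain wall, and this is the meaning of the
numerator in (\ref{def of Gamma}).

{\it Both $\Gamma$ and $\beta_c$ are homogeneous of degree $-1$ in $J$. In
all the proofs, and in the construction of the layers, we therefore assume
that $|J|=1$.} Writing $\Gamma=\Gamma(J)$ and $R_k=2^kM_1$, we then have
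$\Gamma\ge1/2$, because $\Phi(L)\le L$. Moreover, if $M_1\ge 1$,
\begin{equation}\label{elementary}
 \Phi(R_k)\ge M_1\nu(M_1\N)\ge\frac{M_1}{2}
 \quad{\rm and}\quad
 \frac{M_k}{\Phi(R_k)}\le\frac{\Gamma}{k},\qquad k\in\N .
\end{equation}

\begin{Exam}\label{two layers}{\rm
The lattice analogue of the basic L\'evy measure of \cite{hk}, with inner
index $a>0$, outer index $b>0$ and crossover length $R\ge2$, is the
coupling on $\Z$ given by
\[
 J(n)=n^{-1-a}{\bf 1}(n\le R)+R^{b-a}n^{-1-b}{\bf 1}(n>R),\quad n\in\N .
\]
It is decreasing, so that $\nu(m\N)\le|J|/m$ and $M_k=1$ for all $k$. If
$b>1$, then $\Phi$ is bounded. If $a,b\le1$, then $J(n)\ge n^{-2}$ and
$|J|\asymp 1$. If $a>1$, then $\Phi(L)\asymp1$ for $L\le R$, while for
$L\ge R$ it is of order $1+R^{1-a}\ln(L/R)$ when $b=1$, and of order
$1+R^{1-a}(L/R)^{1-b}$ when $b<1$. Thus, with constants depending only on
$a$ and $b$,
\[
 \Gamma(J)\asymp
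 \begin{cases}
 1,&{\rm if}~a\le1,~b\le1,\\
 \ln R,&{\rm if}~a>1,~b<1,\\
 R^{a-1},&{\rm if}~a>1,~b=1,\\
 \infty,&{\rm if}~b>1.
 \end{cases}
\]
}\end{Exam}

For a finite set $B\subset\Z^d$, let $\|x\|_B=|B\setminus(B+x)|$. Then
$\|-x\|_B=\|x\|_B$, and exactly $2\|x\|_B$ of the edges $\{y,y+x\}$,
$y\in\Z^d$, have one end in $B$ and the other outside. The next result
compares $B$ with a single arithmetic progression, for all $x$ at once.

\begin{Prop}\label{boundary}{\rm (Boundaries)}
For every finite nonempty $B\subset\Z^d$, there is a nonzero $g\in\Z^d$
such that
\[
 \|x\|_B\ge|x|_g\wedge|B|^{1/3},\quad x\in\Z^d\setminus\{0\}.
\]
\end{Prop}

\begin{proof}
Let $\ell=|B|^{1/3}$ and $V=\{x\ne0:\|x\|_B<\ell\}$. If $V$ is empty, any
$g$ will do. Otherwise, let $H$ be the group generated by $V$, fix
$v\in V$, and let $a=\|v\|_B$. For a coset $c$ of $\Z v$, let
$f(c)=|B\cap c|$.

A coset which meets $B$ contains a point $y\in B$ with $y-v\notin B$. So
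at most $a$ cosets meet $B$, and one of them, say $c_0$, has
$f(c_0)\ge|B|/a>\ell^2$. For $x\in V$ and any $c$, we have
$f(c+x)\ge f(c)-\|x\|_B>f(c)-\ell$. As $a<\ell$, every coset reached from
$c_0$ by at most $a$ steps in $V$ meets $B$.

If $H/\Z v$ had more than $a$ elements, a ball of radius $a$ in its Cayley
graph with respect to $V$ would have at least $a+1$ elements, which is
impossible. Hence $[H:\Z v]\le\|v\|_B$ for every $v\in V$. In particular
$H$ has rank one, so that $H=\Z g$ for some $g$, and
$|v|_g=[H:\Z v]\le\|v\|_B$ for all $v\in V$. For $x\notin V$, there is
nothing to prove.
\end{proof}

We turn to the operation which merges two blocks. A {\it network} $G$ has
finitely many vertices, two of which are marked $o$ and $z$, and countably
many edges with weights $w\ge0$ of finite sum. Parallel edges are allowed
and loops are discarded. The edges are open independently, with
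probabilities $1-e^{-w}$, and $h(G)$ is the probability that $o$ is
connected to $z$. If $o=z$, then $h(G)=1$.

Let $v\ne z$ be a vertex. Suppose that the edges at $v$ are divided into
{\it active} ones, of total weight $W$, and {\it reserved} ones, of total
weight $W'$. To {\it move} $v$ is to do the following. Pick one active
edge at random, with probability proportional to its weight. Multiply the
weights of the active edges by $1-2/W$, and those of the reserved edges by
$1-e^{-W/4}$. Then identify the two ends of the edge which was picked.

\begin{Prop}\label{contraction}{\rm (Contraction)}
Assume that $o\ne z$, $W\ge12$ and $W'\le W/4$. The random network $G'$
obtained by moving $v$ satisfies
\[
 \mathbb{E}[h(G')]\le h(G)+e^{-3W/4}\,{\bf 1}(v=o).
\]
\end{Prop}

\begin{proof}
Identifying the ends of an edge amounts to declaring it open. The edges
which are not incident to $v$ keep their weights, and we condition on their
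states. Clusters below are those of the graph with $v$ removed. Let
$\delta=e^{-W/4}$, and note that $\delta W\le12e^{-3}<2/3$. We shall use
the elementary bounds
\begin{equation}\label{calculus}
 (1-p)e^{2p}\ge1,\quad 0\le p\le 3/4,\qquad
 (1-q)e^{2q}\ge e^{2q/3},\quad 0\le q\le1/4 .
\end{equation}

First let $v\ne o$. If $o$ and $z$ are in the same cluster, both
conditional probabilities equal $1$. Otherwise, $o$ is connected to $z$ if
and only if $v$ has an open edge to each of their two clusters. Let $Wp$
and $s_0$ be the active and the reserved weight from $v$ to the cluster of
$z$, and let $Wq$ and $t_0$ be those to the cluster of $o$. The total
weights before and after the reduction are
\[
 s=Wp+s_0,\quad t=Wq+t_0,\qquad
 s'=s-2p-\delta s_0,\quad t'=t-2q-\delta t_0 .
\]
In $G$, the conditional probability of the connection is
$(1-e^{-s})(1-e^{-t})$. In $G'$, after averaging over the edge picked, it
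is
\begin{eqnarray}
 &&1-(1-p)e^{-s'}-(1-q)e^{-t'}+(1-p-q)e^{-s'-t'}\nonumber\\
 &&\qquad\le\big(1-(1-p)e^{-s'}\big)\big(1-(1-q)e^{-t'}\big).
 \label{product}
\end{eqnarray}
If $p,q\le3/4$, then by (\ref{calculus}) the two factors are at most
$1-e^{-s}$ and $1-e^{-t}$. If not, we may assume by symmetry that $p>3/4$,
and so $q<1/4$. Then $s-t\ge W/2-W'\ge W/4$, that is,
$e^{-s}\le\delta e^{-t}$. By (\ref{calculus}), and since
$2q/3+\delta t_0\ge\delta t$,
\[
 (1-q)e^{-t'}\ge e^{-t}e^{2q/3+\delta t_0}\ge e^{-t}(1+\delta t)
 \ge e^{-t}+e^{-s}(1-e^{-t}).
\]
Thus the second factor of (\ref{product}) alone is at most
$(1-e^{-s})(1-e^{-t})$.

Now let $v=o$, and define $p$, $s$ and $s'$ as above. The two conditional
probabilities are $1-e^{-s}$ and $1-(1-p)e^{-s'}$. If $p\le3/4$, the second
is at most the first. If $p>3/4$, it exceeds the first by at most
$e^{-s}\le e^{-3W/4}$.
\end{proof}

It remains to construct the layers. As in the series representation of
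\cite{hk}, they are read from the inverse tail
\[
 r(u)=\max\{n\in\N\cup\{\infty\}:\nu([n,\infty])\ge u\},\quad u\in(0,1].
\]
This function is nonincreasing and maps $\Leb$ to $\nu$, so that
$\Phi(L)=\int_0^1(r(u)\wedge L)du$. Let $X(u)=r(u)\xi$ when
$r(u)<\infty$. Divide the interval $\{r=\infty\}$ into pieces, one of
length $J(x)$ for each pair $\pm x$ off the axis, and let $X(u)=x$ on that
piece. Then $r(u)=|X(u)|_\xi$, and $\Leb\{u:X(u)=\pm x\}=J(x)$ for all
$x\neq 0$. Let
\[
 u_0=1,\qquad u_j=2^{-6j-8},\quad j\in\N .
\]
The {\it $j$-th layer} of $J$ is
\begin{equation}\label{layers}
 J_j(x)=\Leb\{u\in(u_j,u_{j-1}]:X(u)=\pm x\},\quad j\in\N .
\end{equation}
Since $J=\sum_jJ_j$, the law of the clusters is unchanged if each edge
$\{x,y\}$ is replaced by parallel edges of weights $\beta J_j(x-y)$, one
for each layer.

\section{High and low temperature behavior}

The two theorems of this section are the two halves of (\ref{main}). In
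the first one, the entropy appears because at each scale every sublattice
has two independent chances of being blocked.

\begin{Thm}\label{high} \underline{\it High temperature behavior}:
Let $J$ be a coupling on $\Z^d$. If $\beta<2^{-8}\Gamma(J)$, then
$\theta(\beta)=0$.
\end{Thm}

\begin{proof}
Assume that $\theta(\beta)>0$. Then $\beta\ge1/2$ by (\ref{mean field}),
which settles the case $M_1=0$. For $M_1\ge1$, we have to show that
\begin{equation}\label{high goal}
 M_1+\cdots+M_K\le256\,\beta\,\Phi(R_K),\quad K\in\N .
\end{equation}
As $\Phi$ is nondecreasing, we may assume that $M_K\ge1$. By
(\ref{elementary}),
\begin{equation}\label{first term}
 M_1\le2\Phi(R_K)\le4\beta\Phi(R_K),
\end{equation}
and so we may also assume that $K\ge2$.

We first choose the scales. Let $I$ be the number of integers $i\ge0$ with
$3i+2\le K$. For $0\le i<I$, let $m_i$ be the least common multiple of
$M_{3i+2},\ldots,M_K$, and let $m_I=1$. Then $m_{i+1}$ divides $m_i$, and
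\begin{equation}\label{lcm}
 M_2+\cdots+M_K\le3\sum_{i<I}m_i,\qquad
 1-\nu(m_i\N)<\sum_{k\ge3i+2}2^{-k}=2^{-3i-1},\quad i<I .
\end{equation}
In particular $m_0\le M_1$. For $0\le i\le I$, let $L_i=4^im_0$, and let
$E_i$ be the set of all the edges $\{x,x+n\xi\}$ with $x\in\Z^d$,
$n\in m_i\N$ and $n\le L_i$. These sets increase with $i$. At any site,
the edges outside $E_i$ have total coupling $2\delta_i$, where
$\delta_i\le2^{-3i-1}+\nu((L_i,\infty])$ for $i<I$. For each
$n\le\infty$, the sum of those $L_i$, $i<I$, which are smaller than $n$ is
at most $\frac43(n\wedge L_{I-1})$. Since $L_{I-1}\le R_K$, we get
\begin{equation}\label{total cost}
 \sum_{i<I}L_i\delta_i\le m_0+\frac43\Phi(R_K)\le4\Phi(R_K).
\end{equation}

Identify the axis with $\Z$. Say that a coset of $m_i\Z$ is
{\it $i$-blocked} at the window $[t,t+L_i)$, $t\in\Z$, if it contains no
open path of edges of $E_i$ from a point smaller than $t$ to a point at
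least $t+L_i$. The window contains exactly $L_i/m_i$ points of the coset,
so the probability $p_i$ of this event depends neither on $t$ nor on the
coset. No edge of $E_i$ can jump over the window. Hence any crossing path
contains a crossing path all of whose edges have an end in the window, and
the event depends on such edges only. Consequently $p_i>0$, and these
events are independent for different cosets, and for windows separated by
gaps of length $L_i$.

Next, we claim that for $i<I$,
\begin{equation}\label{recursion}
 p_{i+1}\ge\exp\left(-2\beta\delta_i\frac{L_{i+1}}{m_{i+1}}\right)
 \big(p_i(2-p_i)\big)^{m_i/m_{i+1}} .
\end{equation}
The first factor is a lower bound for the probability that all the edges
outside $E_i$ with an end in $m_{i+1}\Z\cap[0,L_{i+1})$ are closed. The
second is the probability that each of the $m_i/m_{i+1}$ cosets of $m_i\Z$
in $m_{i+1}\Z$ is $i$-blocked at $[0,L_i)$ or at $[2L_i,3L_i)$. The two
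events are independent. On the first one, an open crossing of
$[0,L_{i+1})$ in $m_{i+1}\Z$ by edges of $E_{i+1}$ contains a crossing by
edges of $E_i$. The latter stays in one coset of $m_i\Z$ and crosses both
small windows, which the second event forbids. This proves
(\ref{recursion}).

We now use the assumption $\theta(\beta)>0$ to bound $p_i$ from above. Let
$\chi_i$ be the mean size of the cluster of $0$ when only $E_i$ is used.
The first $\tau\in\N$ such that $m_i\Z$ is $i$-blocked at
$[(2\tau-1)L_i,2\tau L_i)$ has mean $1/p_i$, and the cluster has at most
$2\tau L_i/m_i$ nonnegative points. By symmetry,
$\chi_i\le4L_i/(m_ip_i)$. Cut each self-avoiding path of the full model at
its edges outside $E_i$. The van den Berg--Kesten inequality then bounds
the mean size of the full cluster by
$\sum_{n\ge0}\chi_i(2\beta\delta_i\chi_i)^n$. This series must diverge, and
therefore
\begin{equation}\label{finite size}
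 m_ip_i\le8\beta L_i\delta_i .
\end{equation}

Finally, let $F_i=-m_i\ln p_i\ge0$. By concavity,
$\ln(2-p)\ge(1-p)\ln2$ on $[0,1]$. So (\ref{recursion}) and
(\ref{finite size}) give
\[
 F_{i+1}\le F_i-m_i(1-p_i)\ln2+8\beta L_i\delta_i
 \le F_i-m_i\ln2+14\beta L_i\delta_i .
\]
Closing the edge $\{0,m_0\}$ shows that $p_0\ge e^{-\beta}$, whence
$F_0\le\beta m_0\le2\beta\Phi(R_K)$. Summing over $i<I$ and using
(\ref{total cost}), we obtain
\[
 \sum_{i<I}m_i\le\frac{58}{\ln2}\,\beta\Phi(R_K)\le84\,\beta\Phi(R_K).
\]
Together with (\ref{first term}) and (\ref{lcm}), this is
(\ref{high goal}).
\end{proof}

The converse is the main step, and it is here that the layers are needed.

\begin{Thm}\label{low} \underline{\it Low temperature behavior}:
Let $J$ be a coupling on $\Z^d$ with $\Gamma(J)<\infty$. If
$\beta\ge2^{20}\Gamma(J)$, then $\theta(\beta)\ge1/2$.
\end{Thm}

\begin{proof}
For $k\in\N$, let
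\[
 \phi_k=
 \begin{cases}
 2^{k/2}\wedge(\Phi(R_k)/M_k),&{\rm if}~M_k\ge1,\\
 2^{k/2},&{\rm if}~M_k=0,
 \end{cases}
 \qquad d_k=\frac{\beta\phi_k}{10}.
\]
By (\ref{elementary}), and since $\Gamma\ge1/2$,
\begin{equation}\label{phi bounds}
 \phi_k\ge\frac12,\qquad\phi_k\ge\frac{k}{4\Gamma},\qquad d_k\ge10^4k .
\end{equation}

Fix a finite box $\Lambda$ containing $o=0$. Let $G_0$ be the network made
of the parallel edges of weights $\beta J_j(x-y)$, in which all the sites
outside $\Lambda$ are identified to one vertex $z$. We shall move vertices
one at a time, until $o$ is identified with $z$. At any time, each vertex
other than $z$ is a subset of $\Lambda$, which we call a {\it block}. We
always move a block $B$ of smallest cardinality, breaking ties by a fixed
rule. The move belongs to {\it stage} $k\in\N$ if
\[
 64^{k-1}\le|B|<64^k .
\]
In a move of stage $k$, the edges at $B$ from the layers $j\le k$ are
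active, and those from the layers $j>k$ are reserved.

The stage never decreases. A block which is moved either joins $z$ or at
least doubles its size. So a given site is in the moved block at most $6$
times per stage, and a given edge has its weight reduced at most $12$ times
per stage. We show by induction on the moves that, in every move of stage
$k$, and whatever the earlier random choices,
\begin{equation}\label{invariant}
 W\ge d_k\quad{\rm and}\quad W'\le W/4 .
\end{equation}

Let $B$ be about to be moved in stage $k$, and assume (\ref{invariant}) for
all the earlier moves. Weights never increase, and so
\[
 W'\le2\beta|B|u_k\le\frac{\beta}{128}\le\frac{\beta\phi_k}{40}
 =\frac{d_k}{4}.
\]
It is therefore enough to prove that the current total weight $D=W+W'$ of
the edges at $B$ satisfies
\begin{equation}\label{degree}
 D\ge\frac{\beta\phi_k}{8}=\frac54\,d_k .
\end{equation}
Take $g$ from Proposition \ref{boundary}. Since $|B|^{1/3}\ge4^{k-1}$, the
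{\it initial} weight of the edges at $B$ from the layers $j,j+1,\ldots$ is
\begin{equation}\label{initial}
 2\beta\int_0^{u_{j-1}}\|X(u)\|_B\,du
 \ge\frac{\beta}{2}\int_0^{u_{j-1}}\big(|X(u)|_g\wedge4^k\big)du .
\end{equation}
By (\ref{phi bounds}) and the induction hypothesis, every edge has kept at
least the fraction
\begin{equation}\label{crude}
 (1-2\cdot10^{-4})^{12k}\ge2^{-k/2}
\end{equation}
of its initial weight. There are three cases.

Assume first that $\Leb\{u:X(u)\notin\Z g\}\ge2^{-k}$. For $j=1$, the right
hand side of (\ref{initial}) is then at least $\beta2^k/2$. By
(\ref{crude}), $D\ge\beta2^{k/2}/2$, and (\ref{degree}) holds.

In the remaining cases, $\Z g$ carries more than $1-2^{-k}\ge1/2$ of the
mass. Hence $g=\pm m\xi$ with $1\le m\le M_k$, and
\begin{equation}\label{on axis}
 |X(u)|_g\ge r(u)/M_k,\quad u\in(0,1].
\end{equation}
Assume next that $M_1>2^kM_k$. We have $r\ge M_1$ on a set of measure at
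least $1/2$. For $j=1$, the right hand side of (\ref{initial}) is thus at
least $\beta2^k/4$, and (\ref{degree}) again follows from (\ref{crude}).

Assume finally that $M_1\le2^kM_k$, that is, $R_k\le4^kM_k$. Let $j\in\N$
be the smallest index such that
\begin{equation}\label{median}
 \int_{u_j}^1(r(u)\wedge R_k)du\ge\frac12\Phi(R_k).
\end{equation}
By minimality, the integral over $(0,u_{j-1}]$ is also at least
$\Phi(R_k)/2$. In view of (\ref{initial}) and (\ref{on axis}), the edges at
$B$ from the layers $j,j+1,\ldots$ have initial weight at least
\[
 \frac{\beta}{2M_k}\int_0^{u_{j-1}}(r(u)\wedge R_k)du
 \ge\frac{\beta\Phi(R_k)}{4M_k}\ge\frac{\beta\phi_k}{4}.
\]
So (\ref{degree}) will follow if each of them has kept half of its weight.
These edges were never active before stage $j$. The fraction which any of
them has lost is therefore at most
\begin{equation}\label{loss}
 12\sum_{i=j}^k\frac{2}{d_i}+12\sum_{i\ge1}e^{-d_i/4}
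 \le\frac{240}{\beta}\left(3+\sum_{i=j}^k\frac{M_i}{\Phi(R_i)}\right)
 +\frac14,
\end{equation}
where we used (\ref{phi bounds}) and $\sum_{i\ge1}2^{-i/2}<3$, and where
sums from $j$ to $k$ are empty if $j>k$. Divide the indices
$i\in[j,k]$ into three groups.
\begin{enumerate}
\item[(a)] $i\le6j$. There are at most $6j$ such indices, and each term is
at most $\Gamma/j$ by (\ref{elementary}). They contribute at most
$6\Gamma$.
\item[(b)] $i>6j$ and $r(u_j)\le R_i$. Then $r\le R_i\le R_k$ on
$[u_j,1]$, and (\ref{median}) gives $\Phi(R_i)\ge\Phi(R_k)/2$. These
indices contribute at most $2(M_1+\cdots+M_k)/\Phi(R_k)\le2\Gamma$.
\item[(c)] $i>6j$ and $r(u_j)>R_i$. Then
$\Phi(R_i)\ge u_jR_i\ge2^{i-6j-8}M_i$. These indices contribute at most
$2^8$.
\end{enumerate}
The bracket in (\ref{loss}) is thus at most $8\Gamma+259\le526\Gamma$. As
$240\cdot526<2^{18}$, the fraction lost is less than $1/2$. This proves
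(\ref{degree}), and with it (\ref{invariant}).

Proposition \ref{contraction} now applies to every move. After at most
$|\Lambda|$ moves, $o$ is identified with $z$, and $h=1$. The block
containing $o$ is moved at most $6$ times per stage. Adding the
inequalities of Proposition \ref{contraction} along the process, we get
\[
 1\le h(G_0)+6\sum_{k\ge1}e^{-3d_k/4}\le h(G_0)+\frac12 .
\]
But $h(G_0)$ is the probability that $0$ is connected to the complement of
$\Lambda$, and it decreases to $\theta(\beta)$ as $\Lambda$ increases to
$\Z^d$.
\end{proof}

\begin{Rem}{\rm
The role of the layers is already visible for $J(n)=n^{-2}$, where
$\phi_k\asymp k$. If all the edges were always active, the bound on the
loss would be of order $\sum_k1/(\beta k)$, which diverges for every
$\beta$. With the layers, the index $j$ in (\ref{median}) is of order $k$.
The edges on which stage $k$ relies have then only paid an amount of order
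$\sum_{i=j}^k1/(\beta i)$, and this is $O(1/\beta)$ uniformly in $k$.
}\end{Rem}

\section{The critical temperature}

We can now state the result for all the models together. It is convenient
to write $\beta_c^1(J)=\beta_c(J)$.

\begin{Thm}\label{critical}
Let $d,Q\in\N$, and let $J$ be a coupling on $\Z^d$.

\noindent (i) We have $2^{-8}\Gamma(J)\le\beta_c^Q(J)\le2^{20}Q\,\Gamma(J)$.

\noindent (ii) If $J(n\xi)$ is nonincreasing in $n\in\N$, then, with
constants depending only on $Q$,
\[
 \beta_c^Q(J)\asymp\sup_{L\ge2}\frac{\ln L}{\Phi(L)}.
\]

\noindent (iii) If $d=1$, and without any further assumption on $J$, then
$\beta_c^Q(J)<\infty$ if and only if
\begin{equation}\label{criterion}
 \liminf_{L\to\infty}\frac{1}{\ln L}\sum_{n=1}^{\infty}(n\wedge L)J(n)>0 .
\end{equation}
\end{Thm}

\begin{proof}
(i) Combine Theorems \ref{high} and \ref{low} with Lemma \ref{comparison}.

(ii) Here $\nu(m\N)\le1/m$, so each $M_k$ is $0$ or $1$. Let
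$\Gamma'=\sup_kk/\Phi(2^k)$. Since $\Phi$ is nondecreasing, $\Gamma'$ is
comparable to the supremum in the statement. Also $\Gamma\le2\Gamma'$,
where for $M_1=0$ we use $\Phi(2)\le2$. Conversely, fix $k$ and let
$i=M_1+\cdots+M_k$, so that $i/\Phi(2^k)\le\Gamma$. If $i<k$, then
$M_{i+1}=0$. Hence $\nu(\{\infty\})\ge2^{-i-1}$, and
$\Phi(2^k)\ge2^{k-i-1}\ge k-i$. In all cases,
$k/\Phi(2^k)\le\Gamma+1\le3\Gamma$.

(iii) For $d=1$, the numerator in (\ref{def of Gamma}) lies between $k$ and
$kM_1$. So $\Gamma<\infty$ if and only if $\inf_k\Phi(2^kM_1)/k>0$. As
$\Phi$ is positive and nondecreasing, this is (\ref{criterion}).
\end{proof}

\begin{Exam}{\rm
A chain may order although its couplings are arbitrarily sparse. Take any
integers $n_1<n_2<\cdots$ with $n_i\ge2^i$, let $J(\pm n_i)=2^{-i}$, and
let $J$ vanish elsewhere. Then $\Phi(2^k)\ge k$, and there is a phase
transition. If the $n_i$ grow fast enough, then
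$\liminf_L(\ln L)^{-1}\sum_{n\le L}nJ(n)=0$. Thus the truncated first
moment, in terms of which the conditions of \cite{dyson2,rt} are stated,
cannot replace $\Phi$ in (\ref{criterion}).

In the other direction, let $J(\pm n_i)=\epsilon_i$, where
$\epsilon_1=1/2$, $n_i=\epsilon_i^{-i}$ and $\epsilon_{i+1}=2^{-in_i}$.
Then $\Phi(n_i)\ge n_i^{1-1/i}$, so the energy is almost linear along a
subsequence. However, $\Phi(2^{in_i})\le n_i+2$, and there is no phase
transition.
}\end{Exam}

\begin{Exam}\label{dyadic}{\rm
The multiplicities have a real effect on the critical temperature. Let
$N\in\N$, and consider in $\Z^2$ the vectors $x_i=(2^{N-i},0)$,
$0\le i\le N$, and $x_{N+1}=(0,1)$. Let $J(\pm x_i)=2^{-2^i}$, and let $J$
vanish elsewhere, so that $1/2<|J|<1$. Then $M_1=2^N$, and
$M_k\ge2^{N-i}$ whenever $1\le i\le N$ and $k\le2^{i+1}-2$. For
$K=2^{N+1}-2$, we get $M_1+\cdots+M_K\ge N2^N$ and
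$\Phi(2^KM_1)\le2^{N+1}$. Hence
\[
 \beta_c(J)\ge2^{-9}N .
\]

On the other hand, let $B$ be finite and nonempty, let $\ell=|B|^{1/3}$,
and take $g$ from Proposition \ref{boundary}. Let $i$ be the first index
with $x_i\notin\Z g$. Then $|x_0|_g\ge2^{i-1}$. So the total coupling
between $B$ and its complement is at least $2^{-2^i}\ell$, and also at
least $2^{i-1}\wedge\ell$. Use the first bound if
$2^i\le\frac12\log_2\ell$, and the second one otherwise. In both cases the
total coupling is at least $\frac1{12}\log_2|B|$. It is also at least $1$,
because $\|x_0\|_B\ge1$. Thus, uniformly in $N$, these couplings satisfy a
logarithmic isoperimetric inequality, as $J(n)=n^{-2}$ does, and yet their
critical points are unbounded.
}\end{Exam}

\section{Concluding remarks}

\noindent $\bullet$ Theorem \ref{critical} tells exactly when the mean
field bound (\ref{mean field}) has the right order over a family of
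couplings: this is so if and only if $|J|\Gamma(J)$ is bounded. Suppose,
for instance, that a fraction $\epsilon>0$ of the mass lies off the axis.
Then $M_k=0$ as soon as $2^{-k}\le\epsilon$, and (\ref{elementary}) gives
\[
 \frac12\le|J|\beta_c(J)\le2^{21}\log_2\frac{2}{\epsilon}.
\]
By Theorem \ref{critical} (ii), weakly coupled nearest neighbor chains
attain the order of the upper bound.

\vspace{1em}
\noindent $\bullet$ The passage to Potts models uses only stochastic
domination. So Theorem \ref{critical} holds equally for the percolation
threshold of the wired random cluster model with any real $Q\ge1$.

\vspace{1em}
\noindent $\bullet$ No attempt was made to optimize the constants in
(\ref{main}). Since the method loses a constant factor in $\beta$, it gives
no information at the critical point itself. In particular, it does not
decide for which couplings the order parameter jumps there, as it does for
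$J(n)=n^{-2}$ by \cite{an,accn}.

\end{document}
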